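\documentclass{amsart}

\usepackage{amsmath, amssymb, amscd}
\usepackage[linktocpage=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\numberwithin{equation}{section}

\newcommand{\Order}{\mathcal{O}}
\newcommand{\Ner}{\mathcal{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbf{G}_{m}}
\newcommand{\Ga}{\mathbf{G}_{a}}
\newcommand{\Affine}{\mathbb{A}}
\newcommand{\sep}{\mathrm{sep}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Lie}{Lie}

\title{Existence of global N\'eron models via polar parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Overkamp and Suzuki proved the two conjectures of Bosch, L\"utkebohmert and Raynaud on global N\'eron models over bases with perfect residue fields, and disproved the first conjecture in general. We give a short proof of their whole theorem by studying the polar parts of the solutions of a single additive equation. As a complement, we prove the second conjecture over every excellent Dedekind scheme.
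\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

\subsection{Background}

Fix an excellent irreducible Dedekind scheme $S$, with field of rational functions $K$, and a smooth connected commutative group scheme $G$ over $K$. By a \emph{N\'eron model} of $G$ we mean a N\'eron lft-model in the sense of \cite[Section 10.1]{BLR90}. This is a smooth separated $S$-group scheme $\Ner$ with generic fiber $G$ such that $\Ner(X) \to G(X_{K})$ is bijective for all smooth $S$-schemes $X$.

Over a local base, the only obstruction to existence is a subgroup isomorphic to $\Ga$. When $S$ has infinitely many points, one has to decide whether the local models fit together. Bosch, L\"utkebohmert and Raynaud proposed the following answer.

\begin{conjecture}[{\cite[Section 10.3]{BLR90}}] \label{conj} \mbox{}
\begin{enumerate}
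\item \label{conjI}
A N\'eron model exists whenever $G$ has no subgroup isomorphic to $\Ga$.
\item \label{conjII}
A quasi-compact N\'eron model exists whenever the only unirational subgroup of $G$ is zero.
\end{enumerate}
\end{conjecture}

They proved \eqref{conjII} for groups with a regular compactification \cite[Section 10.3, Theorem 5]{BLR90}. Overkamp and Suzuki \cite{OS} proved both statements for perfect residue fields and found a counterexample to \eqref{conjI} for imperfect ones. Their existence proof develops N\'eron models for relatively perfect schemes and then applies the duality theory of relatively perfect unipotent groups.

Overkamp \cite{Ove} later gave a proof of \eqref{conjI} for perfect residue fields that avoids duality. It depends instead on Rosengarten's theory of permawound groups \cite{RosP}, notably his embedding theorem. The paper \cite{Ove} also treats pseudo-abelian varieties and derives further counterexamples from Shiho's purity theorem. For \eqref{conjII} with perfect residue fields, the proof in \cite{OS} is the only one known to us.

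\subsection{Main results}

Our aim is a direct proof of the main theorem of \cite{OS}.

\begin{theorem}[{Overkamp--Suzuki \cite[Theorem 1.2]{OS}}] \label{main} \mbox{}
\begin{enumerate}
\item \label{main1}
If all closed points of $S$ have perfect residue fields, then both parts of Conjecture \ref{conj} hold.
\item \label{main2}
Suppose that $K$ has characteristic $p > 0$, that $[K : K^{p}]$ is finite, that $S$ is infinite, and that some closed point has imperfect residue field. Then some unirational wound unipotent group over $K$ has no N\'eron model over $S$.
\end{enumerate}
\end{theorem}

Part \eqref{main1} is the union of Theorems \ref{thmI} and \ref{thmII}, and part \eqref{main2} is Theorem \ref{thmIII}. Beyond standard facts on schemes and algebraic groups, the proof uses three classical results. They are the local existence theorem and the gluing criterion of \cite{BLR90}, recalled in Section \ref{secgeneral}, and Tits's equation for a wound group killed by $p$, recalled in Section \ref{secp}. It needs no relative perfection, duality, permawound groups or cohomology.

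With two further inputs, Popescu's theorem and an extension theorem from \cite{BLR90}, the method gives a result that we have not found in the literature.

\begin{theorem} \label{complement}
Conjecture \ref{conj} \eqref{conjII} holds with no condition on the residue fields.
\end{theorem}

This is proved in Section \ref{secarbitrary}, which is not needed for Theorem \ref{main}.

\subsection{Outline of proof}

For a closed point $s$, let $\Order_{s}$ be the strict henselization of $\Order_{S, s}$ and $K_{s}$ its fraction field. We work with the abstract group
\[
	\Phi_{s}(G) = G(K_{s}) / G(\Order_{s}),
\]
which makes sense for almost all $s$. For Theorem \ref{main} \eqref{main1}, it suffices to show that $\Phi_{s}(G)$ is finitely generated, respectively zero, for almost all $s$ (Proposition \ref{criterion}). A d\'evissage replaces $G$ by \emph{subgroups} of $G$, so that both hypotheses are automatically preserved. It leaves only tori and hypersurfaces $F = 0$ with $F$ additive.

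For such a hypersurface, an element of $\Phi_{s}(G)$ is the polar part of a solution of $F = 0$. Its pole order is bounded independently of $s$. Its coefficients satisfy polynomial equations whose leading forms have no common zero except the origin. Hence $\Phi_{s}(G)$ is finite (Proposition \ref{finite}), and this gives \eqref{conjI}.

If a non-zero polar part exists at infinitely many $s$, then these equations have a non-zero solution over the generic point as well. This yields a tuple $x(T)$ of rational functions over $K$ that has a pole, although $F(x)$ is a polynomial. Taking repeated differences $x(T + a) - x(T)$ kills the polynomial and keeps a pole. The result is a rational curve on $G$, and this gives \eqref{conjII}.

For Theorem \ref{main} \eqref{main2}, we take the group found in \cite{OS} and exhibit infinitely many polar parts at almost every $s$. Its local N\'eron models need not be determined.

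Several ingredients have earlier sources. Bounding poles by the principal part of $F$ is a known technique; see \cite[Chapter VI]{Oes84}, \cite[Section 10.2]{BLR90} and \cite{RosM}. Controlling non-smooth groups by inseparable Weil restrictions occurs in \cite[Section 10.2]{BLR90} and \cite{BCS}. The comparison of models through their $\Order_{s}$-points in Proposition \ref{criterion} is close to the last step in the proof of \cite[Proposition 4.5]{OS}.

\subsection{Conventions}

Group schemes are commutative. A \emph{$K$-group} is a smooth connected group scheme over $K$. A unipotent $K$-group is \emph{wound} if it does not contain $\Ga$. For a ring $A$ of characteristic $p$ and a power $q$ of $p$, we write $A^{q}$ for the subring of $q$-th powers. The set of $n$-tuples is written $A^{\oplus n}$.

The letter $s$ always denotes a closed point of $S$, and ``almost all'' allows finitely many exceptions. The residue field of $\Order_{s}$ is $\kappa_{s}$. To \emph{shrink} $S$ is to replace it by a dense open subscheme. If $S$ is finite, Conjecture \ref{conj} follows from (N1) and (N2) below. We therefore assume that $S$ is infinite.

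%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{General results on integral points}
\label{secgeneral}

A group scheme $G$ of finite type over $K$ extends to a separated group scheme of finite type over a dense open subscheme of $S$, which we call a \emph{model}. After shrinking, any two models agree and any given homomorphism extends to the models. Thus the subgroup $G(\Order_{s}) \subset G(K_{s})$ of \emph{integral} points and the quotient $\Phi_{s}(G)$ are well defined and functorial, up to finitely many $s$. For example, a torus $G$ has a model that is a torus. This model splits over $\Order_{s}$, so
\begin{equation} \label{torus}
	\Phi_{s}(G) \cong \Z^{\dim G} \quad \text{for almost all } s.
\end{equation}

We use the following two results about a $K$-group $G$.
\begin{itemize}
\item[(N1)]
If $G$ does not contain $\Ga$, it has a N\'eron model $\Ner_{s}$ over $\Order_{S, s}$ for each $s$. If moreover $G$ contains no non-zero torus, then $\Ner_{s}$ is quasi-compact \cite[Section 10.2, Theorems 1 and 2]{BLR90}.
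\item[(N2)]
Suppose that all $\Ner_{s}$ exist. Then $G$ has a N\'eron model over $S$ if and only if some smooth model with connected fibers localizes to the identity component $\Ner_{s}^{0}$ for almost all $s$ \cite[Section 10.1, Proposition 9]{BLR90}. The N\'eron model then localizes to $\Ner_{s}$ at every $s$.
\end{itemize}

\begin{proposition} \label{criterion}
Let $G$ be a $K$-group not containing $\Ga$.
\begin{enumerate}
\item \label{crit1}
If $\kappa_{s}$ is perfect and $\Phi_{s}(G)$ is finitely generated for almost all $s$, then $G$ has a N\'eron model.
\item \label{crit2}
If $G$ contains no non-zero torus and $\Phi_{s}(G) = 0$ for almost all $s$, then $G$ has a quasi-compact N\'eron model.
\item \label{crit3}
If $G$ is unipotent and has a N\'eron model, then $\Phi_{s}(G)$ is finite for almost all $s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a smooth model $\mathcal{G}$ with connected fibers. For almost all $s$, the mapping property gives a birational homomorphism $u_{s} \colon \mathcal{G}_{\Order_{S, s}} \to \Ner_{s}^{0}$. If $u_{s}$ is surjective, then it is quasi-finite for dimension reasons, and so it is an isomorphism by Zariski's main theorem. Recall also that $G(K_{s}) = \Ner_{s}(\Order_{s})$ surjects onto $\Ner_{s}(\kappa_{s})$ by Hensel's lemma.

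\eqref{crit1}
Let $C$ be the cokernel of $u_{s}$ over the algebraically closed field $\kappa_{s}$. The group $C(\kappa_{s})$ is a quotient of $\Ner_{s}^{0}(\Order_{s}) / \mathcal{G}(\Order_{s}) \subset \Phi_{s}(G)$, so it is finitely generated. Since $C$ is smooth and connected, $C(\kappa_{s})$ is also divisible by every prime invertible in $\kappa_{s}$. Hence it is finite and $C = 0$. So $u_{s}$ is an isomorphism for almost all $s$, and (N2) applies.

\eqref{crit2}
For almost all $s$, the map $\mathcal{G}(\kappa_{s}) \to \Ner_{s}(\kappa_{s})$ is onto. The $\kappa_{s}$-points are dense in the special fiber of $\Ner_{s}$, so $\Ner_{s} = \Ner_{s}^{0}$ and $u_{s}$ is an isomorphism. By (N2) there is a N\'eron model. It agrees with $\mathcal{G}$ outside finitely many fibers, and these fibers are quasi-compact by (N1).

\eqref{crit3}
By (N2), we have $\Phi_{s}(G) = \Ner_{s}(\Order_{s}) / \Ner_{s}^{0}(\Order_{s})$ for almost all $s$. This group is finite by (N1).
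\end{proof}

We also record some standard facts about Frobenius.

\begin{proposition} \label{frobenius}
Let $K$ have characteristic $p > 0$.
\begin{enumerate}
\item \label{frob1}
Suppose that $[K : K^{p}] = p^{r}$ is finite. Then $[\kappa_{s} : \kappa_{s}^{p}] = p^{r - 1}$ for every $s$. If $\Spec R \subset S$ is an open neighborhood of $s$ and $q$ is a power of $p$, then $R$ is finite over $R^{q}$ and
\begin{equation} \label{basechange}
	\Order_{s} = R \otimes_{R^{q}} \Order_{s}^{q},
	\qquad
	K_{s} = R \otimes_{R^{q}} K_{s}^{q}.
\end{equation}
\item \label{frob2}
In that situation, after shrinking, $S = \Spec R$ and there are units $t_{1}, \dots, t_{r}$ of $R$ such that, for every $q$, their monomials with exponents in $\{0, \dots, q - 1\}$ form a basis of $R$ over $R^{q}$.
\item \label{frob3}
If some closed point has perfect residue field, then $[K : K^{p}] = p$.
\end{enumerate}
\end{proposition}

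\begin{proof}
\eqref{frob1}
The ring $R$ is the integral closure of the excellent ring $R^{q}$ in $K$, so it is finite over $R^{q}$. The rings $\Order_{s}$ and $K_{s}$ are direct limits of \'etale $R$-algebras, and the relative Frobenius of an \'etale algebra is an isomorphism. This gives \eqref{basechange}. In particular, $\Order_{s}$ is free of rank $p^{r}$ over $\Order_{s}^{p}$. Reducing modulo the $p$-th power of a uniformizer gives $p^{r} = p [\kappa_{s} : \kappa_{s}^{p}]$.

\eqref{frob2}
Take a $p$-basis of $K$. For $q = p$, the monomials form a basis generically, hence also after shrinking. The general case follows by iteration.

\eqref{frob3}
The completion $\widehat{K}$ at that point is a Laurent series field over a perfect field, and it is separable over $K$ by excellence. Hence $[K : K^{p}] \le [\widehat{K} : \widehat{K}^{p}] = p$. Equality holds because a uniformizer is not a $p$-th power.
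\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Existence of N\'eron models: groups killed by \texorpdfstring{$p$}{p}}
\label{secp}

Let $K$ have characteristic $p > 0$, and let $G$ be a wound unipotent $K$-group killed by $p$. By a theorem of Tits \cite[Lemma B.1.7 and Proposition B.1.13]{CGP15}, $G$ is isomorphic to the kernel of a homomorphism $\Ga^{n} \to \Ga$ of the form
\begin{equation} \label{tits}
	F = P + \sum_{i = 1}^{n} \sum_{p^{j} < q_{i}} c_{ij} X_{i}^{p^{j}},
	\qquad
	P = \sum_{i = 1}^{n} c_{i} X_{i}^{q_{i}},
\end{equation}
where the $q_{i}$ are powers of $p$ and the \emph{principal part} $P$ has no non-trivial zero in $K^{\oplus n}$.

For the rest of this section, assume that the residue fields are perfect, so that $[K : K^{p}] = p$. Shrink $S$ so that $S = \Spec R$ and $F$ has coefficients in $R$. We use the model $F = 0$. Thus a point is integral when its coordinates are, and $\Phi_{s}(G)$ is a subgroup of $(K_{s} / \Order_{s})^{\oplus n}$. Put
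\[
	q = \max_{i} q_{i}, \qquad N = 2q.
\]

\begin{proposition} \label{poles}
For almost all $s$, the following hold.
\begin{enumerate}
\item \label{poles1}
The additive map $P \colon (K_{s} / \Order_{s})^{\oplus n} \to K_{s} / \Order_{s}$ is injective.
\item \label{poles2}
The coordinates of any $x \in G(K_{s})$ have poles of order at most $N$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{poles1}
The map of finite $R^{q}$-modules
\[
	\bigoplus_{i} R^{q_{i}} \to R,
	\qquad
	(z_{i}) \mapsto \sum_{i} c_{i} z_{i},
\]
is injective, because $P$ has no non-trivial zero. After shrinking $S$, its cokernel is free, so it is split injective. Now tensor it over $R^{q}$ with $K_{s}^{q} / \Order_{s}^{q}$. By \eqref{basechange}, we obtain an injection $\bigoplus_{i} K_{s}^{q_{i}} / \Order_{s}^{q_{i}} \to K_{s} / \Order_{s}$. This is the assertion.

\eqref{poles2}
Let $s$ satisfy \eqref{poles1}, let $v$ be the normalized valuation of $K_{s}$, and let $\pi$ be a uniformizer. Put $\mu = \max_{i} (- q_{i} v(x_{i}))$, which we may assume positive. Every term of $(F - P)(x)$ has valuation at least $- \mu / 2$. Since $F(x) = 0$, the same holds for $P(x)$. Let $e = \lceil \mu / (2q) \rceil$ and $x_{i}' = \pi^{e q / q_{i}} x_{i}$. Then $P(x') = \pi^{e q} P(x)$ is integral, so $x'$ is integral by \eqref{poles1}. Therefore $\mu \le e q < \mu / 2 + q$, which gives $\mu < N$.
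\end{proof}

\begin{proposition} \label{finite}
The group $\Phi_{s}(G)$ is finite for almost all $s$.
\end{proposition}

\begin{proof}
Take $s$ as in Proposition \ref{poles}. Identify the completion of $\Order_{s}$ with $\kappa_{s}[[\pi]]$. Completion does not change $K_{s} / \Order_{s}$, so each element of $\Phi_{s}(G)$ has a unique representative in $\kappa_{s}((\pi))^{\oplus n}$ of the form
\[
	x_{i} = \sum_{l = 1}^{N} a_{il} \pi^{-l},
	\qquad a_{il} \in \kappa_{s}.
\]
Treat the $a_{il}$ as variables. For $1 \le d \le N q$, let $f_{d}, g_{d} \in \kappa_{s}[a_{il}]$ be the coefficients of $\pi^{-d}$ in $F(x)$ and in $P(x)$. Since $F$ is additive with integral coefficients, the $f_{d}$ vanish on $\Phi_{s}(G)$.

Give $a_{il}$ the weight $q / q_{i}$. Then $g_{d}$ is homogeneous of weight $q$, and all monomials of $f_{d} - g_{d}$ have smaller weight. By Proposition \ref{poles} \eqref{poles1}, the origin is the only common zero of the $g_{d}$ over the algebraically closed field $\kappa_{s}$. By the Nullstellensatz, every monomial of sufficiently large weight $w$ equals $\sum_{d} b_{d} g_{d}$, with $b_{d}$ homogeneous of weight $w - q$. Modulo the $f_{d}$, this monomial is congruent to $\sum_{d} b_{d} (g_{d} - f_{d})$, whose monomials have weight less than $w$. Hence $\kappa_{s}[a_{il}] / (f_{1}, \dots, f_{Nq})$ is finite-dimensional, and the $f_{d}$ have finitely many common zeros.
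\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Existence of N\'eron models: the general case}

In the two propositions of this section, the characteristic and the residue fields are arbitrary. The first says that only a smooth connected affine part of a kernel matters for $\Phi_{s}$.

\begin{proposition} \label{exact}
Let $f \colon G \to H$ be a surjective homomorphism of $K$-groups. There is a smooth connected affine subgroup $L \subset \ker f$ such that
\[
	\Phi_{s}(L) \to \Phi_{s}(G) \to \Phi_{s}(H)
\]
is exact for almost all $s$.
\end{proposition}

\begin{proof}
Call a homomorphism \emph{$\Phi$-injective} if it is injective on $\Phi_{s}$ for almost all $s$. Closed immersions are $\Phi$-injective. So is $\Res_{K' / K} g$ for any finite purely inseparable extension $K' / K$ and any proper homomorphism $g$ of $K'$-groups. Indeed, the normalization $S'$ of $S$ in $K'$ is finite flat over $S$ by excellence. After shrinking, $g$ extends to a proper morphism of quasi-projective models over $S'$, and their Weil restrictions are models over $S$. The scheme $S' \times_{S} \Spec \Order_{s}$ is normal, and it is finite and radicial over $\Order_{s}$, so it is the spectrum of a discrete valuation ring. The claim now follows from the valuative criterion of properness.

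Consider the closed subgroup schemes $L \subset \ker f$ for which $G / L \to H$ is $\Phi$-injective. One of them is $\ker f$. As $G$ is noetherian, we may choose a minimal one, $L$. Apply Chevalley's structure theorem to the reduced identity component of $L$ over the perfect closure of $K$. We obtain a finite purely inseparable extension $K' / K$ and a smooth connected affine subgroup $L' \subset L_{K'}$ with $L_{K'} / L'$ proper.

Let $L_{1}$ be the kernel of $G \to \Res_{K' / K}(G_{K'} / L')$. By adjunction $(L_{1})_{K'} \subset L'$, so $L_{1} \subset L$. In the commutative square
\[
	\begin{CD}
		G / L_{1} @>>> \Res_{K' / K}(G_{K'} / L') \\
		@VVV @VVV \\
		G / L @>>> \Res_{K' / K}(G_{K'} / L_{K'}),
	\end{CD}
\]
the top arrow is a closed immersion and the right arrow is the Weil restriction of a proper homomorphism. Hence the left arrow is $\Phi$-injective, and minimality gives $L_{1} = L$. It follows that $L_{K'} = L'$, so $L$ is smooth, connected and affine.

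In particular, $G \to G / L$ extends to a smooth surjection of models. By Hensel's lemma, it is onto on integral points for almost all $s$. For almost all $s$, a point of $G(K_{s})$ with integral image in $H$ has integral image in $G / L$, and therefore lies in $G(\Order_{s}) + L(K_{s})$.
\end{proof}

Call a $K$-group \emph{basic} if it is a torus, or if $K$ has characteristic $p > 0$ and the group is wound unipotent and killed by $p$.

\begin{proposition} \label{devissage}
Let $G$ be a $K$-group not containing $\Ga$. Suppose that, for each basic subgroup $L \subset G$, the group $\Phi_{s}(L)$ is finitely generated (resp.\ zero) for almost all $s$. Then the same holds for $\Phi_{s}(G)$.
\end{proposition}

\begin{proof}
The hypotheses pass to subgroups. By Proposition \ref{exact} with $H = 0$, we may assume that $G$ is affine. Over a perfect field, such a group is the product of a torus and a unipotent group. Thus $G$ is a torus if $K$ has characteristic zero, and also if $K$ has characteristic $p$ and $p G = G$. In the remaining case $\dim p G < \dim G$. Apply Proposition \ref{exact} to $p \colon G \to p G$. The resulting subgroup $L$ is basic, and $p G \subset G$ is covered by induction on the dimension.
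\end{proof}

\begin{theorem} \label{thmI}
If the residue fields are perfect, every $K$-group not containing $\Ga$ has a N\'eron model over $S$.
\end{theorem}

\begin{proof}
For a basic group, $\Phi_{s}$ is finitely generated for almost all $s$, by \eqref{torus} and Proposition \ref{finite}. Apply Propositions \ref{devissage} and \ref{criterion} \eqref{crit1}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Quasi-compactness and rational curves}

Assume that the residue fields are perfect. In the next two propositions, $G$, $F$, $R$, $q$ and $N$ are as in Section \ref{secp}. We shrink $S = \Spec R$ so that Proposition \ref{frobenius} \eqref{frob2} holds, with a single element $t = t_{1}$. The first step moves a pole from $S$ to the affine line over $K$.

\begin{proposition} \label{transfer}
Suppose that $\Phi_{s}(G) \ne 0$ for infinitely many $s$. Then there is a tuple
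\begin{equation} \label{almost}
	x \in K(T)^{\oplus n} \setminus K[T]^{\oplus n}
	\quad \text{with} \quad
	F(x) \in K[T].
\end{equation}
\end{proposition}

\begin{proof}
Fix a power $Q \ge N q$ of $p$, and put
\[
	\widetilde{F}(Y, W) = W^{Q} F(Y / W^{N}) \in R[Y_{1}, \dots, Y_{n}, W].
\]
Let $\Order$ be a discrete valuation ring over $R$ with uniformizer $\varepsilon$, and let $y \in \Order^{\oplus n}$. The condition that $x = y / \varepsilon^{N}$ has a pole while $F(x)$ has none is equivalent to the condition
\begin{equation} \label{truncated}
	\widetilde{F}(y, \varepsilon) = 0,
	\qquad
	y \not\equiv 0 \pmod{\varepsilon^{N}}
\end{equation}
in the $R$-algebra $\Order / \varepsilon^{Q}$.

We put these truncated rings into a family. For an $R$-algebra $\Lambda$, set
\[
	B_{\Lambda} = R \otimes_{R^{Q}} \Lambda = \Lambda[\varepsilon] / (\varepsilon^{Q}),
	\qquad
	\varepsilon = t \otimes 1 - 1 \otimes t.
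\]
The second description holds because $R = R^{Q}[X] / (X^{Q} - t^{Q})$. We regard $B_{\Lambda}$ as an $R$-algebra through the \emph{left} factor. A tuple $y \in B_{\Lambda}^{\oplus n}$ has $n Q$ coordinates in $\Lambda$ with respect to the basis $1, \varepsilon, \dots, \varepsilon^{Q - 1}$. In these coordinates, the first condition in \eqref{truncated} is a system of polynomial equations over $R$, independent of $\Lambda$. The second says that certain coordinates are not all zero. So there is a locally closed subscheme $Z \subset \Affine_{R}^{n Q}$ such that, for every field $\Lambda$ over $R$, the set $Z(\Lambda)$ consists of the solutions of \eqref{truncated} in $B_{\Lambda}$.

First take $\Lambda = \kappa_{s}$. The residue field of $\Order_{s}^{Q}$ is $\kappa_{s}^{Q} = \kappa_{s}$. Hence \eqref{basechange} gives an isomorphism of $R$-algebras $\Order_{s} / \pi^{Q} \cong B_{\kappa_{s}}$, where $\pi$ is a uniformizer. We may choose $\pi$ to lift $\varepsilon$. The hypothesis and Proposition \ref{poles} \eqref{poles2} now show that $Z(\kappa_{s}) \ne \emptyset$ for infinitely many $s$. The image of $Z$ in $S$ is constructible, so it contains the generic point. Therefore $Z(\Lambda) \ne \emptyset$ for some finite extension $\Lambda$ of $K$.

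Every finite extension of a field $E$ with $[E : E^{p}] = p$ is simple \cite{BM40}. So $\Lambda \cong K^{Q}[T] / (g)$ over $K^{Q}$ for a monic polynomial $g$, and
\[
	B_{\Lambda} = K \otimes_{K^{Q}} \Lambda \cong K[T] / (g)
\]
as $R$-algebras. This ring is local of length $Q$. Hence $g = h^{Q}$ with $h \in K[T]$ irreducible, and $B_{\Lambda} \cong \Order / h^{Q}$ for $\Order = K[T]_{(h)}$.

Lift $\varepsilon$ to a uniformizer of $\Order$, and lift a solution of \eqref{truncated} to $\Order^{\oplus n}$. We obtain $x \in K(T)^{\oplus n}$ with a pole at $h$ such that $F(x) \in \Order$. By partial fractions, we can subtract an element of $\Order^{\oplus n}$ so that $x$ has entries in $K[T, 1 / h]$. The pole remains, and since $F$ is additive we have $F(x) \in \Order \cap K[T, 1 / h] = K[T]$.
\end{proof}

\begin{proposition} \label{difference}
If there is a tuple as in \eqref{almost}, then $G$ has a non-zero unirational subgroup.
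\end{proposition}

\begin{proof}
Choose such an $x$ for which $g = F(x)$ has least degree, where $\deg 0 = - \infty$. The poles of $x$ in $\overline{K}$ form a non-empty finite set. As $K$ is infinite, there is $a \in K$ such that this set is disjoint from its translate by $a$. Then $x(T + a) - x(T)$ still has a pole in $\overline{K}$, and
\[
	F \bigl( x(T + a) - x(T) \bigr) = g(T + a) - g(T).
\]
If $g \ne 0$, the right-hand side has smaller degree than $g$. Hence $g = 0$.

Thus $x$ is a non-constant morphism $U \to G$ on a dense open $U \subset \Affine_{K}^{1}$. After subtracting its value at a $K$-point of $U$, we may assume that its image contains $0$. The subgroup it generates is then a non-zero $K$-group, and it is the image of a morphism $U^{m} \to G$ of the form $\sum_{i} \pm x(T_{i})$ \cite[Proposition 2.2]{Bor91}. So this subgroup is unirational.
\end{proof}

\begin{theorem} \label{thmII}
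If the residue fields are perfect, every $K$-group whose only unirational subgroup is zero has a quasi-compact N\'eron model over $S$.
\end{theorem}

\begin{proof}
Such a group contains neither $\Ga$ nor a non-zero torus, since these are unirational. By Propositions \ref{transfer} and \ref{difference}, each of its basic subgroups has $\Phi_{s} = 0$ for almost all $s$. Apply Propositions \ref{devissage} and \ref{criterion} \eqref{crit2}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Non-existence for imperfect residue fields}

Assume the hypotheses of Theorem \ref{main} \eqref{main2}, and write $[K : K^{p}] = p^{r}$. By Proposition \ref{frobenius} \eqref{frob1}, we have $r \ge 2$ and every $\kappa_{s}$ is imperfect. N\'eron models restrict to open subschemes, so we may shrink $S$ and choose $t_{1}, \dots, t_{r}$ as in Proposition \ref{frobenius} \eqref{frob2}. Let $I = \{0, \dots, p - 1\}^{r}$. In multi-index notation, put
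\[
	P = \sum_{i \in I} t^{i} X_{i}^{p},
	\qquad
	F = P - X_{0},
	\qquad
	G = \ker(F \colon \Ga^{I} \to \Ga).
\]
This is the group $\nu(r)_{K}$ of \cite[Section 8]{OS}.

\begin{theorem} \label{thmIII}
The group $G$ is a unirational wound unipotent $K$-group, and it has no N\'eron model over $S$.
\end{theorem}

In view of Proposition \ref{criterion} \eqref{crit3}, this follows from the next two propositions. The first uses the tangent space argument of \cite[Proposition 8.4]{OS}, with explicit curves in place of subgroups.

\begin{proposition}
The group $G$ is smooth, connected, wound unipotent and unirational.
\end{proposition}

\begin{proof}
Over $\overline{K}$, the polynomial $P$ is the $p$-th power of a linear form not proportional to $X_{0}$. So $G_{\overline{K}} \cong \Ga^{p^{r} - 1}$. Given a polynomial map $\Affine_{K}^{1} \to G$ of degree $d > 0$, its coefficients of degree $d$ would form a non-trivial zero of $P$ over $K$. Hence $G$ is wound.

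Fix $i \in I \setminus \{0\}$. Put $a = t^{i}$ and $f = a T^{p} / (1 - a T^{p})$. The identity $(1 - u)^{p - 1} = 1 + u + \dots + u^{p - 1}$ gives
\[
	f = f^{p} + \sum_{j = 1}^{p - 1} a^{j} \Bigl( \frac{T^{j}}{1 - a T^{p}} \Bigr)^{p}.
\]
Write $a^{j} = b_{j}^{p} t^{\langle j i \rangle}$, where $\langle j i \rangle \in I$ is the reduction of $j i$ modulo $p$ and $b_{j} \in K$. These $p - 1$ indices are distinct and non-zero, and $b_{1} = 1$. We therefore get a rational curve $\gamma_{i}$ on $G$ by setting
\[
	X_{0} = f,
	\qquad
	X_{\langle j i \rangle} = \frac{b_{j} T^{j}}{1 - a T^{p}}
	\quad (1 \le j \le p - 1),
\]
with all other coordinates zero. We have $\gamma_{i}(0) = 0$, and $\gamma_{i}'(0)$ is the $i$-th coordinate vector. These vectors form a basis of $\Lie G = \{X_{0} = 0\}$. So the rational map $\sum_{i \ne 0} \gamma_{i}(T_{i})$ to $G$ is \'etale at the origin, and hence dominant.
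\end{proof}

\begin{proposition}
The group $\Phi_{s}(G)$, computed with the model $F = 0$, is infinite for every $s$.
\end{proposition}

\begin{proof}
Let $\pi$ be a uniformizer of $\Order_{s}$. By \eqref{basechange}, the map $P \colon \Order_{s}^{\oplus I} \to \Order_{s}$ is bijective. For $f \in \Order_{s}$, define $y(f) \in \Order_{s}^{\oplus I}$ by
\[
	P(y(f)) = \pi^{p - 1} f.
\]
The map $y$ is additive and satisfies $y(z^{p} f) = z \, y(f)$. Moreover, $\pi$ divides $y(f)$ if and only if it divides $f$. So $f \mapsto y(f)_{0}$ induces an additive map $\lambda \colon \kappa_{s} \to \kappa_{s}$ with $\lambda(z^{p} f) = z \lambda(f)$. It is non-zero, because some coordinate $y(1)_{i}$ is a unit and $y(t^{-i})_{0} = y(1)_{i}$.

If $\lambda(f) \ne 0$, we can solve $z^{p - 1} = \lambda(f) / f$ in the separably closed field $\kappa_{s}$, and then $\lambda$ fixes $z^{p} f$. Thus every $\kappa_{s}^{p}$-line in $\kappa_{s}$ not contained in $\ker \lambda$ contains a non-zero fixed point. Since $\kappa_{s}^{p}$ is infinite and $[\kappa_{s} : \kappa_{s}^{p}] > 1$, there are infinitely many fixed points.

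Let $f \in \Order_{s}$ lift a fixed point, and put $x = y(f) / \pi$. Then
\[
	F(x) = (f - y(f)_{0}) / \pi \in \Order_{s}.
\]
As $\Order_{s}$ is strictly henselian, there is $w \in \Order_{s}$ with $w^{p} - w = - F(x)$. Adding $w$ to $x_{0}$ gives a point of $G(K_{s})$ with the same polar part as $x$. Distinct fixed points give distinct polar parts, because $y$ is injective modulo $\pi$.
\end{proof}

This completes the proof of Theorem \ref{main}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Quasi-compactness for arbitrary residue fields}
\label{secarbitrary}

We now make no assumption on the residue fields or on $[K : K^{p}]$. An ultraproduct will take the place of the scheme $Z$ in Proposition \ref{transfer}. We need the following valuative property, which is called pseudo-properness in \cite{BCS} and is established there in greater generality.

\begin{proposition} \label{pseudoproper}
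Let $G$ be a $K$-group whose only unirational subgroup is zero. Let $A$ be a discrete valuation ring that is geometrically regular over $K$. Then $G(A) = G(\Frac A)$.
\end{proposition}

\begin{proof}
By Popescu's theorem \cite[Tag 07GC]{Sta}, $A$ is a filtered direct limit of smooth $K$-algebras. So a point of $G(\Frac A)$ comes from $G(B[1 / b])$ for some smooth $K$-algebra $B$ mapping to $A$ and some $b \in B$ mapping to a uniformizer. Passing to a connected component, we may take $B$ to be a domain. By \cite[Section 10.3, Theorem 1]{BLR90}, the hypothesis on $G$ implies that every rational map from a smooth $K$-scheme to $G$ is defined everywhere. Hence the point comes from $G(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{complement}]
We use Propositions \ref{devissage} and \ref{criterion} \eqref{crit2} as in the proof of Theorem \ref{thmII}. It remains to show that $\Phi_{s}(G) = 0$ for almost all $s$, when $G = \ker F$ is as in \eqref{tits} and has no non-zero unirational subgroup. We may assume that $S = \Spec R$ and that $F$ has coefficients in $R$.

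Suppose that there are non-integral points $x_{s} \in G(K_{s})$ for infinitely many $s$. Let $V$ be the ultraproduct of these rings $\Order_{s}$ with respect to a non-principal ultrafilter. It is a valuation ring whose maximal ideal has a generator $\pi \ne 0$. It contains $K$, since a non-zero element of $R$ is a unit at almost all $s$. The $x_{s}$ define a point $x \in G(\Frac V) \setminus G(V)$.

The ideal $\mathfrak{p} = \bigcap_{j} \pi^{j} V$ is prime, and $A = V / \mathfrak{p}$ is a discrete valuation ring. Its fraction field $E$ is the residue field of the valuation ring $V_{\mathfrak{p}}$, and $V$ is the inverse image of $A$ in $V_{\mathfrak{p}}$.

We claim that $A$ is geometrically regular over $K$. Let $K' / K$ be finite and purely inseparable, and let $R'$ be the normalization of $R$ in $K'$. Since $R'$ is a finitely presented $R$-module, $K' \otimes_{K} V = R' \otimes_{R} V$ is the ultraproduct of the discrete valuation rings $R' \otimes_{R} \Order_{s}$. So it is local with principal maximal ideal, and the same holds for its quotient $K' \otimes_{K} A$. This quotient is finite free over $A$, hence noetherian of dimension one. It is therefore regular, which proves the claim.

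In particular, $E / K$ is separable. It follows that $P$ has no non-trivial zero over $E$. Indeed, such a zero would be defined over a smooth $K$-subalgebra of $E$, and would specialize to a non-trivial zero over $K^{\sep}$. This is impossible, because the injection $\bigoplus_{i} K^{q_{i}} \to K$, $(z_{i}) \mapsto \sum_{i} c_{i} z_{i}$, stays injective after tensoring over $K^{q}$ with $(K^{\sep})^{q}$.

Next we show that $x \in G(V_{\mathfrak{p}})$. Let $w$ be the valuation of $V_{\mathfrak{p}}$, and suppose that $\min_{i} q_{i} w(x_{i}) < 0$. Let $J$ be the set of indices attaining the minimum, and choose $j \in J$ with $q_{j}$ largest. Put $z_{i} = x_{i} / x_{j}^{q_{j} / q_{i}}$ for $i \in J$, and $z_{i} = 0$ otherwise. Then $z \in V_{\mathfrak{p}}^{\oplus n}$, $z_{j} = 1$, and
\[
	0 = F(x) / x_{j}^{q_{j}} \equiv P(z) \pmod{\mathfrak{p} V_{\mathfrak{p}}}.
\]
This contradicts the preceding paragraph.

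So $x$ has an image in $G(E)$. By Proposition \ref{pseudoproper}, this image lies in $G(A)$. Hence $x \in G(V)$, contrary to its construction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
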